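\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tJ}{\widetilde J}
\newcommand{\Luko}{L{\"u}k{\H o}}
\DeclareMathOperator{\Var}{Var}
\numberwithin{equation}{section}

\begin{document}

\title{The Kim--Kusner Trefoil Minimizes the M\"obius Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the least M\"obius energy of a trefoil knot is
$74.4120\ldots$, and that it is attained only by the M\"obius images of
the torus knot found by Kim and Kusner in 1993. This identifies the
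minimizer of the M\"obius energy in a nontrivial knot type. The proof
rests on a conformally invariant inequality for average chord lengths,
applied in a parametrization that is found by a degree argument.
\end{abstract}

\maketitle

\section{Introduction}

Knot energies were invented to give each knot type a best shape. The
most studied of them is O'Hara's \cite{ohara}
\[
E(c):=\iint\Big(\frac1{|c(s)-c(t)|^2}-\frac1{d(s,t)^2}\Big)
|c'(s)|\,|c'(t)|\,ds\,dt ,
\]
where $c$ is a closed curve in $\R^3$ and $d$ is distance along $c$.
Freedman, He, and Wang \cite{fhw} showed that $E$ is M\"obius invariant,
that its least value $4$ belongs to the round circles, and that every
prime knot type contains a minimizer. These minimizers are smooth
\cite{fhw,he}.

Identifying minimizers has been much harder. Abrams, Cantarella, Fu,
Ghomi, and Howard \cite{acfgh} proved that the circle minimizes a large
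class of energies. Agol, Marques, and Neves \cite{amn} used min-max
theory to prove that the standard Hopf link minimizes the M\"obius cross
energy of nontrivial links. For nontrivial knots, O'Hara's survey
\cite{survey} records that no minimum value of $E$ is known, nor is the
number of minimizers. We know of no later publication that determines
either.

For the trefoil there has long been a candidate.

\begin{definition}
For $0<\beta<1/3$, let $c_\beta$ be a stereographic image in $\R^3$ of
the unit-speed spherical curve
\[
s\mapsto\Big(\tfrac12\sqrt{1-9\beta^2}\;e^{2is},\ \beta e^{3is}\Big)\in\C^2 .
\]
The \emph{Kim--Kusner trefoil} $c_*$ is $c_\beta$ for the root
$\beta=0.209436\ldots$ of
\begin{equation}\label{root}
1+3\beta-28\beta^2-44\beta^3-45\beta^4+225\beta^5=0 .
\end{equation}
\end{definition}

Kim and Kusner \cite{kk} showed that $c_*$ is a critical point of $E$
and, with Stengle, computed its energy. Their experiments and those of
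Kusner and Sullivan \cite{ks} led to the conjecture that $c_*$ is the
minimizing trefoil. Our main result confirms this.

\begin{thm}\label{main}
Every trefoil knot $c$ in $\R^3$ satisfies
\[
E(c)\ \ge\ E(c_*)=4+\pi^2\,
\frac{1+\beta-\beta^2+15\beta^3}{\beta\sqrt{1+2\beta-15\beta^2}}
=74.4120\ldots,
\]
with equality if and only if $c$ is a M\"obius image of $c_*$.
\end{thm}

Reflections count as M\"obius transformations, so both handednesses are
covered. No symmetry of $c$ is assumed.

Our starting point is the method of \Luko\ \cite{luko} and of
\cite{acfgh}. There convexity bounds the energy below by an average of
squared chord lengths, and Fourier series evaluate that average. This
method does not see the knot type. However, the M\"obius energy can be
treated this way in \emph{any} parametrization. When we compare with
$c_*$ in place of the circle, only the first Fourier mode has the wrong
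sign. We remove it by choosing the parametrization, and knottedness
enters through the degree of the map whose zero we need. The use of
degree to cancel a low mode goes back to Hersch \cite{hersch} and to Li
and Yau \cite{liyau}. Our quadratic forms are continuous analogues of
Connelly's stress matrices \cite{connelly}.

Section~\ref{sec:wirt} contains the basic inequality. It leaves us two
parameters short, and in Section~\ref{sec:family} we supply them by
deforming the inequality. Section~\ref{sec:proof} gives the degree
argument, and Section~\ref{sec:other} comments on other knots. All
decimals below are roundings of explicit elementary expressions. No
numerical integration or computer search is involved.

\section{A Wirtinger type inequality for the trefoil}\label{sec:wirt}

Functions are defined on $S^1=\R/2\pi\Z$, and $f=\sum f_ke^{iks}$. We write
\[
\Delta f=f(s)-f(t),\quad u=s-t,\quad x=\sin^2\tfrac u2,\quad
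y=\cos^2\tfrac u2,\quad D_0=4x,
\]
and we normalize the energy as $e(c):=(E(c)-4)/2\pi$.

For a smooth knot with a regular parametrization $c$, put
\[
P=1/|c'|,\qquad D(s,t)=P(s)P(t)\,|\Delta c|^2,\qquad X=(P,\,Pc,\,P|c|^2).
\]
Thus $X$ is the classical lift of $c$ to the light cone of the Lorentz
form $|f|^2-pq$ on triples $(p,f,q)\in\R\times\R^3\times\R$. Direct
calculation gives
\[
\la X,X\ra=0,\qquad \la X',X'\ra=1,\qquad \la\Delta X,\Delta X\ra=D .
\]
M\"obius transformations act on $X$ by Lorentz transformations, and they
preserve $D$.

\begin{lemma}\label{param}
In every smooth parametrization,
$e(c)=\frac1{2\pi}\iint(1/D-1/D_0)\,ds\,dt$.
\end{lemma}

\begin{proof}
Let $L$ be the length of $c$ and $\epsilon_\pm=d(s,s\pm\epsilon)$. Then
$1/\epsilon_++1/\epsilon_-=2P/\epsilon+O(\epsilon)$, so
\[
\iint_{|u|>\epsilon}\frac{|c'(s)||c'(t)|}{d(s,t)^2}
=\int\Big(\frac1{\epsilon_+}+\frac1{\epsilon_-}-\frac4L\Big)|c'|\,ds
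=\frac{4\pi}\epsilon-4+O(\epsilon).
\]
On the other hand,
$\iint_{|u|>\epsilon}1/D_0=2\pi\cot(\epsilon/2)=4\pi/\epsilon+O(\epsilon)$.
\end{proof}

\begin{definition}
A \emph{pair} $(\Omega,\lambda)$ consists of a smooth real function
$\lambda$ on $S^1$ and a positive symmetric kernel $\Omega$ such that
$D_0(\Omega-D_0^{-2})$ is smooth on $S^1\times S^1$. Its \emph{value} and
its \emph{form} are
\begin{align*}
A&:=\frac1\pi\iint\Big(\sqrt\Omega-\frac1{D_0}\Big)-\frac1{2\pi}\int\lambda,\\
J(f)&:=2\pi\sum_k\frac{|k|^3-|k|}6|f_k|^2+\frac1{2\pi}\int\lambda|f'|^2
-\frac1{2\pi}\iint(\Omega-D_0^{-2})|\Delta f|^2 .
\end{align*}
\end{definition}

The form is defined on $H^{3/2}(S^1,\C)$, and $J(f,g)$ denotes its
polarization. Constants lie in its kernel. The last two terms are bounded
on $H^1$, so $J$ is a compact perturbation of a coercive form. We extend
$J$ to $\R^3$-valued functions by summing over components.

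\begin{lemma}\label{basic}
Let $c$ parametrize a smooth knot, with $P\in H^2$ positive. For every pair,
\begin{equation}\label{eq:basic}
e(c)\ \ge\ A+J(Pc)-J(P,P|c|^2)+\delta,\qquad
\delta:=\frac1{2\pi}\iint\frac{(1-\sqrt\Omega\,D)^2}{D}.
\end{equation}
Equality holds if $P$ is smooth.
\end{lemma}

\begin{proof}
Let $P$ be smooth. For $k\ge0$, expanding the Fej\'er kernel gives
\[
\int\frac{k^2D_0-4\sin^2(ku/2)}{D_0^2}\,du=2\pi\,\frac{k^3-k}6 .
\]
Apply $J$ to $X$ using the Lorentz form. Since $\la X',X'\ra=1$ and
$\la\Delta X,\Delta X\ra=D$, we get
\[
J(Pc)-J(P,P|c|^2)=\frac1{2\pi}\int\lambda
+\frac1{2\pi}\iint\Big(\frac1{D_0}-\Omega D\Big).
\]
Adding $A$ and $\delta$ gives $e(c)$, by Lemma~\ref{param}. In general,
approximate $P$ in $H^2$ by smooth functions with the same $\int1/P$, and
apply Fatou's lemma to $\delta$.
\end{proof}

Now consider $c_\beta$. With $b=\beta^2$, its kernel is
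\begin{equation}\label{Dstar}
D=(1-9b)\sin^2u+4b\sin^2\tfrac{3u}2=4xQ,\qquad Q=b+(1-17b)y+16by^2 .
\end{equation}
Note that $1-Q=x(1-b+16by)\ge0$. Put $w=1+2\beta-15\beta^2$. Substituting
$\tan(u/2)$ as the variable, we find
\[
\int\frac{du}Q=\frac{2\pi(1+1/\beta)}{\sqrt w},\qquad
\int\frac{y\,du}Q=\frac{2\pi}{\sqrt w}.
\]
With Lemma~\ref{param}, these give the formula for $E(c_\beta)$ in
Theorem~\ref{main}. Its derivative in $\beta$ vanishes exactly when
\eqref{root} holds. From now on $\beta$ is that root, so
$b=0.04386\ldots$. We write $D_*$ for \eqref{Dstar} and
$e_*=e(c_*)=11.2064\ldots$.

The \emph{standard pair} is $(D_*^{-2},\lambda_*)$, where the constant
$\lambda_*$ is chosen so that its form $J_*$ vanishes on $e^{2is}$.

\begin{thm}\label{wirt}
The standard pair has value $e_*$, and $J_*(f)=\sum m_{|k|}|f_k|^2$, where
\begin{gather*}
m_0=m_2=m_3=0,\qquad -146.7<m_1<-146.6,\\
m_4>149,\quad m_5>288,\quad m_6>509,\quad m_7>476,\quad m_k>10k^2\ \ (k\ge8).
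\end{gather*}
In particular $J_*(f)\ge0$ whenever $f_{\pm1}=0$.
\end{thm}

\begin{proof}
By the choice of $\lambda_*$,
\[
m_k=\int\frac{k^2\sin^2u-4\sin^2(ku/2)}{D_*^2}\,du .
\]
By \eqref{Dstar}, $m_3=\frac{d}{db}e(c_\beta)=0$. Let
$I_n=\int y^nQ^{-2}du$. Simplifying the integrands gives $m_1=-I_0/4$ and
$m_3=4I_1-I_0/4$, and then
\begin{gather*}
m_1=-4I_1,\qquad m_4=16I_2,\\
m_5=m_5-m_3=8(I_1-4I_2+8I_3),\qquad m_6=96I_2-256(I_3-I_4).
\end{gather*}
The same substitution as before gives
\[
I_2=\frac\pi{\sqrt w}\Big(1+\frac{1+\beta}w\Big)\approx9.3258,\qquad
I_1=I_2+\frac{\pi(1+1/\beta)}{w^{3/2}}\approx36.658 .
\]
Division by $Q$ then gives $I_3\approx4.5927$ and $I_4\approx3.0860$.
Hence $m_1,m_4,m_5,m_6$ are approximately $-146.63$, $149.2$, $288.8$,
$509.5$.

Since $|\sin nu|\le n|\sin u|$ (as in \cite{acfgh}) and $D_*\le D_0$, we
may replace $D_*$ by $D_0$ to obtain
\[
m_k-m_{k-2}=\int\frac{4\sin u\,\big((k-1)\sin u-\sin(k-1)u\big)}{D_*^2}\,du
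\ge2\pi(k-1)(k-2).
\]
The other bounds follow by induction. Finally, the five components of the
lift of $c_*$ span
\[
\K_0:=\operatorname{span}\{1,\cos2s,\sin2s,\cos3s,\sin3s\},
\]
which is the real kernel of $J_*$. So Lemma~\ref{basic} applied to $c_*$
gives $A=e_*$.
\end{proof}

\begin{remark}\label{count}
Suppose a knot has a parametrization with $P\in\K_0$ and
$\int e^{-is}Pc\,ds=0$. Then Lemma~\ref{basic} and Theorem~\ref{wirt}
give $e(c)\ge e_*$. These are six real equations. But $\int1/P$ must be
the length of the knot, so $P$ has only four free parameters.
\end{remark}

\section{Inequalities for deformed kernels}\label{sec:family}

We now deform the standard pair along a path. Rotating this path will
provide the two missing parameters.

All pairs in this section are invariant under $s\mapsto s+\pi/2$ and
$s\mapsto-s$, acting on both variables of $\Omega$. Let
$V_j\subset H^{3/2}(S^1,\C)$ consist of the functions whose frequencies
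are congruent to $j$ modulo $4$. These four spaces are $J$-orthogonal,
and $V_3=\overline{V_1}$. Put
\[
h=e^{is}+e^{-3is}\in V_1,\qquad\text{so that } h(0)=2,\quad h(\pi/4)=0 .
\]

\begin{definition}
Such a pair is \emph{admissible} for a closed hyperplane $\Pi\subset V_1$ if
\begin{enumerate}
\item[(a)] $A>e_*$;
\item[(b)] $J(f)>0$ for all nonconstant $f$ in $V_0$ or in $V_2$;
\item[(c)] $J(e^{is})<0$ and $J(h)<0$;
\item[(d)] $J(f)>\frac12J(e^{2is})\,\|f\|_\infty^2$ for all nonzero $f\in\Pi$.
\end{enumerate}
\end{definition}

The form is affine in $(\Omega,\lambda)$ and the value is concave.
Therefore the pairs admissible for a given $\Pi$ form a convex set.

\begin{thm}\label{path}
There is a continuous path of pairs $(\Omega_r,\lambda_r)$, $0\le r\le T$,
starting at the standard pair, with the following properties.
\begin{enumerate}
\item For each $r>0$ the pair is admissible for some hyperplane.
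\item At $r=T$ it is admissible for $\{f\in V_1: f(0)=0\}$.
\item For $r\le1$ we have $A_r\ge e_*+0.02r^2$. Also
$J_r-J_*=rJ'+O(r^2)$ as forms on $H^1$, where $J'$ couples only
frequencies that differ by $4$.
\end{enumerate}
\end{thm}

The frequencies in $V_1$ are $1,-3,5,-7,\dots$, and we call the
corresponding coefficients $z_1,z_3,z_5,z_7,\dots$. Given numbers
$p_3,p_5,\dots\in[0,1]$, let
\[
\Pi(p):=\Big\{f\in V_1:\ z_1=-\sum_{k\ge3}p_kz_k\Big\}.
\]
On this hyperplane $\|f\|_\infty\le\sum_{k\ge3}(1+p_k)|z_k|$.

The first part of the path modulates $D_*^{-2}$ near antipodal points.
Let $W_n=x^n/\int x^n\,du$, so that $\int W_n\cos\ell u\,du=(-1)^\ell\rho^n_\ell$,
where
\[
\rho_\ell^n:=\binom{2n}{n+\ell}\Big/\binom{2n}n .
\]
Put $\Lambda_n=(1-\rho_2^n)/2$ and
$\theta_\ell^n=\Lambda_n\ell^2-2+2(-1)^\ell\rho_\ell^n$. The superscript
on $\rho$ and $\theta$ is an index. We have $\theta_0^n=\theta_2^n=0$,
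$\Lambda_{20}\approx0.08874$, $\Lambda_{30}\approx0.06149$, and
\[
\begin{array}{c|rrrrrrr}
\ell&1&2&3&4&5&6&7\\\hline
\theta^{20}_\ell&-3.8160&0&-2.4887&0.3318&-0.3650&1.5315&2.1739\\
\theta^{30}_\ell&-3.8740&0&-2.9348&0.1657&-1.3407&0.8234&0.6176\\
\rho^{30}_\ell&0.9677&0.8770&0.7441&0.5909&0.4390&0.3048&0.1977
\end{array}
\]
For $0\le r\le1$, let $\omega=25r\cos(2s+2t)+3.5r^2$ and define
\begin{align*}
\Omega_r&=D_*^{-2}+2\omega W_{20}+0.032\,\omega^2W_{30},\\
\lambda_r&=\lambda_*+0.1r^2+\Lambda_{20}(7r^2+50r\cos4s)\\
&\qquad+\Lambda_{30}(10r^2+0.392r^4+5.6r^3\cos4s).
\end{align*}

\begin{lemma}\label{first}
These pairs satisfy (3) of Theorem~\ref{path}. For $0<r\le1$ they are
admissible for $\Pi(0.6r,0.4r,0,0,\dots)$.
\end{lemma}

\begin{proof}
\emph{The value.} Since $1/b<23$, we have
$Q/b\le1+6y+21y^2\le x^{-6}$, and so $D_*x^5\le4b$. Also
$\int x^{20}du\approx0.78773$ and $\int x^{30}du\approx0.64452$. It
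follows that $D_*^2W_{20}^2\le0.032\,W_{30}$ and $25D_*^2W_{20}<0.98$.
Hence
\[
\sqrt{\Omega_r}\ \ge\ D_*^{-1}+\omega D_*W_{20}\ >\ 0 .
\]
By \eqref{Dstar}, $\int D_*W_{20}\,du=\Lambda_{20}-b\theta_3^{20}$. Therefore
\[
A_r-e_*\ge r^2\big(-7b\theta_3^{20}-0.1-10.392\Lambda_{30}\big)
\ge r^2(0.764-0.1-0.640).
\]

\emph{The matrix.} Let $M_{j,k}=J_r(e^{ijs},e^{iks})$ and $\ell=|j+k|/2$.
We have
\[
\Delta e^{ijs}\,\overline{\Delta e^{iks}}
=2e^{i(j-k)(s+t)/2}\big(\cos\tfrac{(j-k)u}2-\cos\ell u\big).
\]
So the only entries that can be nonzero are
\begin{align*}
M_{k,k}&=m_\ell+0.1r^2\ell^2+7r^2\theta^{20}_\ell
+(10r^2+0.392r^4)\theta^{30}_\ell,\\
M_{j,k}&=25r\theta^{20}_\ell+2.8r^3\theta^{30}_\ell&&(|j-k|=4),\\
M_{j,k}&=10r^2\big((-1)^\ell\rho^{30}_\ell-\rho^{30}_4\big)&&(|j-k|=8).
\end{align*}
This completes the proof of (3) and of (a).

\emph{High frequencies.} Let $|j|,|k|\ge4$. If $|j-k|=4$, then $\ell\ge6$
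and $0\le\theta^n_\ell\le\Lambda_n(\ell^2-4)=\Lambda_njk$. Thus
$2|M_{j,k}f_jf_k|\le2.4(j^2|f_j|^2+k^2|f_k|^2)$. If $|j-k|=8$, then
$|M_{j,k}|<7$. On the diagonal $M_{k,k}\ge m_{|k|}$, except that
$M_{k,k}\ge m_5-14$ when $|k|=5$.

Among these frequencies, those with $|k|\le7$ have only one neighbor at
distance $4$. Those with $5\le|k|\le7$ have only one at distance $8$.
By Theorem~\ref{wirt}, the block $|j|,|k|\ge4$ is therefore at least
$\sum d_{|k|}|f_k|^2$, where
\[
d_4=96,\quad d_5=207,\quad d_6=415,\quad d_7=351,\quad d_k=4.9k^2\ \ (k\ge8).
\]
This proves (b) on $V_0$.

On $V_2$ we treat even and odd functions separately. We have
$M_{2,2}=0.4r^2$, $M_{2,-2}=0$, $|M_{2,6}|+|M_{2,-6}|\le11.7r$, and
$|M_{2,10}|\le2.9r$. Positivity follows from
$11.7^2/415+2.9^2/490<0.35<0.4$.

\emph{The space $V_1$.} Up to rounding, the entries that involve the
frequency $1$ or $-3$ are
\begin{align*}
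M_{1,1}&=m_1-65.35r^2-1.52r^4,& M_{-3,-3}&=-45.87r^2-1.15r^4,\\
M_{1,-3}&=-95.40r-10.85r^3,& M_{-3,5}&=-15.59r^2,\\
M_{1,5}&=-62.22r-8.22r^3,& M_{-3,-7}&=-9.13r-3.75r^3,\\
M_{1,-7}&=-13.35r^2,& M_{-3,-11}&=-7.89r^2,\\
M_{1,9}&=-10.30r^2.
\end{align*}
Their signs give (c). Now substitute $z_1=-r(0.6z_3+0.4z_5)$. The
coefficient of $|z_3|^2$ becomes
\begin{align*}
M_{-3,-3}-1.2rM_{1,-3}+0.36r^2M_{1,1}
&\ge r^2(15.79-11.67r^2-0.55r^4)\\
&\ge3.5r^2 .
\end{align*}
The entry coupling $z_3$ to $z_5$ becomes
\begin{multline*}
M_{-3,5}-0.6rM_{1,5}-0.4rM_{1,-3}+0.24r^2M_{1,1}\\
\approx r^2(24.71-6.41r^2-0.36r^4),
\end{multline*}
which lies between $0$ and $18r$. The entries coupling $z_3$ to
$z_7,z_9,z_{11}$ have absolute value at most $9.2r$, $6.2r$, $7.9r$.

In the high block, the substitution increases the coefficient of
$|z_5|^2$. It also adds entries of size at most $5.4$ and $4.2$ coupling
$z_5$ to $z_7$ and $z_9$. So this block is at least $\sum d_k'|z_k|^2$,
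with $d_5'=197$, $d_7'=345$, $d_9'=392$, and $d'_k=d_k$ for $k\ge11$. Since
\[
\frac{18^2}{197}+\frac{9.2^2}{345}+\frac{6.2^2}{392}+\frac{7.9^2}{592}
<2.1<0.9\,(3.5-1),
\]
completing squares gives
$J_r(f)\ge r^2|z_3|^2+0.1\sum_{k\ge5}d_k'|z_k|^2$ on the hyperplane. By
Cauchy--Schwarz, $\|f\|_\infty^2\le(2.56r^{-2}+0.3)J_r(f)$. As
$\frac12J_r(e^{2is})=0.2r^2$, this proves (d).
\end{proof}

The rest of the path concentrates the kernel at the two chords
$\{0,\pi\}$ and $\{\pi/2,3\pi/2\}$. For $j\in\Z/4\Z$, let $\Gamma_j$ be
the periodized Gaussian density with mean $j\pi/2$ and variance $v$. For
\[
\alpha\in\{2,\tfrac54\},\qquad 0<v\le\tfrac1{30},\qquad \tfrac12\le\eta\le1,
\]
put $\Lambda=\frac14(\alpha+\frac58\alpha^2-1)$. Let $B(\alpha,v,\eta)$
be the pair
\[
\Omega=\Big(\frac1{4x}+\alpha x\Big)^2
+\frac{2\pi\eta^2}v\sum_j\Gamma_j(s)\Gamma_{j+2}(t),\qquad
\lambda=2\pi\Lambda+4\pi\eta^2\sum_j\Gamma_j .
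\]
Write $F_k=e^{-vk^2/2}$, and let $\Pi_v=\Pi(F_3/F_1,F_5/F_1,\dots)$.

\begin{lemma}\label{second}
\begin{enumerate}
\item $B(2,\frac1{30},0.7)$ is admissible for $\Pi(0.6,0.4,0,\dots)$ and
for $\Pi_{1/30}$.
\item $B(\frac54,v,1)$ is admissible for $\Pi_v$.
\item If $v$ is small enough, then $B(\frac54,v,\eta)$ is admissible for
$\Pi_v$ for all $\eta\in[\frac12,1]$, and $B(\frac54,v,\frac12)$ is
admissible for $\Pi(1,1,\dots)=\{f(0)=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Condition (a).} The unit discs about the four points
$(j\pi/2,j\pi/2+\pi)$ of the torus are disjoint. On them $x>1/2$, so
$1/(4x)+\alpha x\le\alpha+1/4$. Let $\kappa=(\alpha+1/4)v$. For $q\ge0$
the function $g\mapsto\sqrt{g^2+q}-g$ is nonincreasing. Integrating over
the discs in polar coordinates therefore gives
\[
A\ge2\pi(\alpha-\Lambda)-8\eta^2
+8\int_0^{1/(2v)}\big(\sqrt{\kappa^2+\eta^2e^{-z}}-\kappa\big)\,dz .
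\]
This bound increases as $v$ decreases. With $S=\sqrt{\kappa^2+\eta^2}$,
the integral over $(0,\infty)$ equals
\[
2(S-\kappa)-2\kappa\log\frac{S+\kappa}{2\kappa},
\]
and for $v=1/30$ the omitted tail is less than $10^{-5}$. We obtain
\begin{align*}
A&\ge7.068+8(1.0108-0.49)>11.23&&\text{in case (1)},\\
A&\ge5.927+8(1.6672-1)>11.26&&\text{in case (2)}.
\end{align*}
In case (3) the bound tends, uniformly in $\eta$ as $v\to0$, to
$2\pi(\alpha-\Lambda)+8(2\eta-\eta^2)>11.9$.

\emph{Conditions (b) and (c).} Let $\bar f_j$ and $\Var_jf$ be the mean
and variance of $f$ for the density $\Gamma_j$. From the definition of $J$,
\begin{multline}\label{JB}
J(f)=2\pi\sum_{k\ne0}\sigma_{|k|}|f_k|^2
+\frac{2\eta^2}v\sum_j\Big(v\int\Gamma_j|f'|^2-\Var_jf\Big)\\
-\frac{\eta^2}v\sum_j|\bar f_j-\bar f_{j+2}|^2 .
\end{multline}
Here $\sigma_k=(k^3-k)/6+\Lambda k^2-\alpha-\alpha^2q_k$, with $q_1=5/4$,
$q_2=5/8$, and $q_k=3/4$ for $k\ge3$. Thus $\sigma_2=0$, we have
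$\sigma_k\ge k^3/6$ for $k\ge4$, and
\[
\begin{array}{c|rrrrr}
&\sigma_1&\sigma_3&\sigma_5&\sigma_7&\sigma_9\\\hline
\alpha=2&-6.125&6.875&36.875&93.875&185.875\\
\alpha=5/4&-2.8965&4.3379&25.244&68.604&142.416
\end{array}
\]
In particular, the sum of $1/\sigma_k$ over odd $k\ge11$ is at most $0.015$.

The Gaussian Poincar\'e inequality says that
$\Var_jf\le v\int\Gamma_j|f'|^2$, with equality only if $f$ is affine on
$\R$. So the middle term of \eqref{JB} is positive for nonconstant
periodic $f$. The last term vanishes on $V_0$ and $V_2$, which gives (b).
Moreover
\[
J(e^{2is})=8\eta^2v^{-1}(4v-1+e^{-4v})\le64\eta^2v .
\]
On $V_1$ the last term equals $-16\eta^2v^{-1}|\sum F_kz_k|^2$, and the
middle term is at most $8\eta^2\|f'\|_\infty^2$. Hence
$J(e^{is})<\eta^2(8-15/v)<0$ and $J(h)<10+\eta^2(128-54/v)<0$. This is (c).

\emph{Condition (d).} Discard the middle term of \eqref{JB}. On $\Pi(p)$
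we are left with
\[
\frac{J(f)-\frac12J(e^{2is})\|f\|_\infty^2}{2\pi}\ \ge\
\|a\|^2-\Big|\sum\mathsf u_ka_k\Big|^2-\Big|\sum\mathsf v_ka_k\Big|^2
-\Big(\sum\mathsf w_k|a_k|\Big)^2 .
\]
Here $k$ runs over odd integers $\ge3$, the norm is that of $\ell^2$,
$a_k=\sqrt{\sigma_k}\,z_k$, and
\[
\mathsf u_k=p_k\sqrt{\frac{|\sigma_1|}{\sigma_k}},\quad
\mathsf v_k=(F_k-F_1p_k)\sqrt{\frac{8\eta^2}{\pi v\sigma_k}},\quad
\mathsf w_k=(1+p_k)\sqrt{\frac{16\eta^2v}{\pi\sigma_k}} .
\]
So (d) holds if $\sum(\mathsf u_k^2+\mathsf v_k^2+\mathsf w_k^2)<1$. In
case (1) the terms of this sum are bounded above as follows.
\[
\begin{array}{l|ccccc|c}
&k=3&5&7&9&\ge11&\text{total}\\\hline
\Pi(0.6,0.4,0,\dots)&0.751&0.103&0.079&0.014&0.012&0.959\\
\Pi_{1/30}&0.725&0.081&0.016&0.004&0.004&0.830
\end{array}
\]

Now let $\alpha=5/4$, so that $\sum1/\sigma_k<0.307$. For $\Pi_v$ we have
$\mathsf v=0$ and
\[
\sigma_k(\mathsf u_k^2+\mathsf w_k^2)\le2.8965\,e^{-8v}+64v/\pi<2.9 .
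\]
The last step holds at $v=0$ and at $v=1/30$, and in between by
convexity. So the sum is less than $0.9$.

Finally let $p_k=1$, $\eta=1/2$, and $v\to0$. Then $\mathsf u$ is fixed,
with $\|\mathsf u\|^2<0.9$, and $\|\mathsf w\|\to0$. Each $\mathsf v_k$
tends to $0$, while by Riemann sums
\[
\|\mathsf v\|^2\to\frac6\pi\int_0^\infty\frac{(1-e^{-z^2/2})^2}{z^3}\,dz
=\frac{3\log2}\pi<0.7 .
\]
Hence $\la\mathsf u,\mathsf v\ra\to0$. For small $v$ the Gram matrix of
$\mathsf u,\mathsf v$ thus has norm less than $0.9$, and (d) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{path}]
Follow the pairs of Lemma~\ref{first} up to $r=1$. Continue along line
segments to $B(2,\frac1{30},0.7)$ and then to $B(\frac54,\frac1{30},1)$.
The two ends of each segment are admissible for a common hyperplane, so
the whole segment is. Then decrease $v$ until Lemma~\ref{second}(3)
applies, and decrease $\eta$ to $\frac12$.
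\end{proof}

\section{Proof of the inequality for trefoils}\label{sec:proof}

We first restore the five-dimensional kernel that was used in
Remark~\ref{count}. Extend the path of Theorem~\ref{path} to be constant
for $r\ge T$, and put $\nu=\max(r-T,0)$. With $s_j=a+j\pi/2$, define
\[
R_a(f)=\frac1{16}\sum_{j\in\Z/4\Z}|f(s_j)-f(s_{j+1})|^2,\qquad
R'_a(f)=\frac1{16}\sum_{j\in\Z/4\Z}|f(s_j)-f(s_{j+2})|^2 .
\]
The spaces $V_j$ are orthogonal for these forms too. On $V_0,V_1,V_2$,
the form $R_a(f)$ is $|f(a)|^2$ times $0,\frac12,1$ respectively, and
$R'_a(f)$ is $|f(a)|^2$ times $0,1,0$.

\begin{lemma}\label{kernel}
There are continuous functions $\xi_0,\xi_1,\xi_2\ge0$ of $r\ge0$, of
order $O(r^2)$ at $0$, such that
\[
\tJ_r:=J_r-\xi_0R_0-\xi_1R_{\pi/4}-\xi_2R'_{\pi/4}-\nu R_0'
\]
has a real kernel of dimension five. Moreover, for real $f$,
\begin{equation}\label{index}
\tJ_r(f)\ge-C\,|\tJ_r(f,e^{is})|^2,
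\end{equation}
where $C$ is locally bounded in $r$.
\end{lemma}

\begin{proof}
At $r=0$ take $\xi_i=0$ and use Theorem~\ref{wirt}. Let $r>0$. By (b),
$J_r$ is coercive on $V_2$. Let $\xi_0$ be its minimum over even
$f\in V_2$ with $f(0)=1$. Let $\xi_1$ be its minimum over odd $f\in V_2$
with $f(\pi/4)=1$. The even functions in $V_2$ vanish at $\pi/4$, and the
odd ones vanish at $0$. So $\tJ_r$ is nonnegative on $V_2$, with a
two-dimensional kernel. On $V_0$ it is nonnegative, and its kernel
consists of the constants. Also
\[
\xi_0+\xi_1\le J_r(\cos2s)+J_r(\sin2s)=J_r(e^{2is}),
\]
which is $O(r^2)$ at $0$.

On $V_1$ consider
\[
G(f)=J_r(f)-(\nu+\tfrac12\xi_0)|f(0)|^2-\tfrac12\xi_1|f(\pi/4)|^2 .
\]
By (d), and by Theorem~\ref{path}(2) when $\nu>0$, the form $G$ is
positive definite on a hyperplane. By (c), $G(h)<0$. So $G$ is
nondegenerate, hence invertible, and it has index one. Let $\chi\in V_1$
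satisfy $G(f,\chi)=f(\pi/4)$ for all $f$. It is $G$-orthogonal to $h$,
so $G(\chi)>0$. Put $\xi_2=1/G(\chi)$. Then
\[
\tJ_r(f)=G(f)-|G(f,\chi)|^2/G(\chi)\qquad\text{on }V_1 .
\]
This form has kernel $\C\chi$ and index one. Since $\tJ_r(e^{is})<0$, it
is nonnegative on the orthogonal complement of $e^{is}$. The same holds
on $V_3$ by conjugation. This gives the dimension count, and
\eqref{index} with $C=2/|\tJ_r(e^{is})|$.

The $\xi_i$ are obtained by inverting continuous families of forms, so
they are continuous for $r>0$. Finally, let
\[
f=e^{-3is}-h\,G(e^{-3is},h)/G(h).
\]
Then $f$ is $\tJ_r$-orthogonal to $h$, so $\tJ_r(f)\ge0$. As
$|f(\pi/4)|=1$, we get $\xi_2\le G(f)=O(r^2)$.
\end{proof}

For $\zeta=re^{4i\varphi}\in\C$, rotate the $r$-th pair and the form
$\tJ_r$ through the angle $\varphi$. That is, put
$\tJ_\zeta(f)=\tJ_r(f(\cdot+\varphi))$. This is well defined, and it is
continuous in $\zeta$. It still satisfies \eqref{index}. By
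Theorem~\ref{path}(3) and Lemma~\ref{kernel}, it is real differentiable
at $\zeta=0$.

The form $\tJ_\zeta-J_*$ is bounded on $H^1$. So the real kernel
$\K_\zeta$ of $\tJ_\zeta$ lies in $H^2$, and it is the kernel of a
Fredholm operator $H^2\to H^{-1}$. Its dimension is constant. Hence
$\K_\zeta$ varies continuously in $H^2$, and differentiably at $\zeta=0$.
Let
\[
\M=\Big\{(\zeta,P):\ \zeta\in\C,\ P\in\K_\zeta,\ P>0,\ \int\frac{ds}P=1\Big\}.
\]
Write $\bar P$ for the mean of $P$. The functions of mean zero in
$\K_\zeta$ form a vector bundle of rank four over $\C$, which is
necessarily trivial. So $P\mapsto P/\bar P-1$ identifies $\M$ with an
open subset of $\R^6$.

Let $\gamma\colon\R/\Z\to\R^3$ be a smooth unit-speed knot of any type.
Each point of $\M$ defines a parametrization
$c(s)=\gamma\big(\int_0^s1/P\big)$ of speed $1/P$. We obtain a continuous map
\[
Z_\gamma\colon\M\to\C^3,\qquad Z_\gamma(\zeta,P)=\tJ_\zeta(Pc,e^{is}).
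\]
Apply Lemma~\ref{basic} with the rotated pair. Evaluated on the lift $X$,
the forms $R_a$ and $R_a'$ are sums of values of $D/16$, so they are
nonnegative. Also $\tJ_\zeta(P,P|c|^2)=0$, because $P\in\K_\zeta$. Therefore
\begin{equation}\label{key}
e(\gamma)\ \ge\ A_r+\delta+\tJ_\zeta(Pc)
+\frac\nu8\Big(D(\varphi,\varphi+\pi)
+D\big(\varphi+\tfrac\pi2,\varphi+\tfrac{3\pi}2\big)\Big).
\end{equation}
At a zero of $Z_\gamma$, \eqref{index} shows that all terms after $A_r$
are nonnegative. It remains to find a zero.

\begin{lemma}\label{compact}
Let $\gamma_\tau$, $0\le\tau\le1$, be a smooth isotopy of unit-speed
knots of length one. Then the zeros of all the maps $Z_{\gamma_\tau}$ lie
in a compact subset of $\M$.
\end{lemma}

\begin{proof}
Along the isotopy, energy and curvature are bounded, and chord length is
at least a fixed multiple of distance along the knot. Constants below may
depend on these bounds. Let $(\zeta,P)$ be a zero.

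\emph{Step 1: $\zeta$ is bounded.} Let $r>T$, and shift the parameter so
that $\varphi=0$. Let $P^{(j)}$ be the component of $P$ in $V_j$. Since
$h(\pi/4)=0$, the equation $\tJ_r(P,h)=0$ reads
\[
(2\nu+\xi_0)\,P^{(1)}(0)=J_T(P,h).
\]
The right side is the integral of $P$ against a fixed smooth function, so
its modulus is at most $C\bar P$. Now
\[
4P^{(1)}(0)=P(0)-P(\pi)-i\big(P(\tfrac\pi2)-P(\tfrac{3\pi}2)\big).
\]
Also $P^{(0)}$ is constant, so $\sum_jP(j\pi/2)=4\bar P$. If $\nu$ is
large, it follows that $P\ge\bar P/2$ at both points of $\{0,\pi\}$ or at
both points of $\{\pi/2,3\pi/2\}$.

By Cauchy--Schwarz, the integral of $1/P$ over any half circle is at
least $\pi/(2\bar P)$. So the chord between these two points has length
at least a fixed multiple of $1/\bar P$. The corresponding value of $D$
is thus bounded below by a positive constant, and \eqref{key} bounds $\nu$.

\emph{Step 2: $\bar P$ is bounded.} By Step 1 we have
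$\|P\|_{H^2}\le C\bar P$ and $\sqrt\Omega\ge g_0>0$. Where $D\ge2/g_0$,
the integrand of $\delta$ is at least $g_0^2D/4$. So \eqref{key} gives
$\iint D\le C$. Hence there is a point of the knot, which we take as the
origin, such that
\begin{equation}\label{conc}
\int P|c|^2\,ds\le C/\bar P .
\end{equation}
This translation does not change $Z_{\gamma_\tau}$, since $P\in\K_\zeta$.

Suppose that $\bar P\to\infty$ along a sequence of zeros. Let $\hat c$ be
a round circle of length one, traversed with speed $1/P$, that passes
through the origin at the same parameter as $c$ and with the same
tangent. Then $|\hat c|\le C|c|$ and $|c-\hat c|\le C|c|^2$. By
\eqref{conc}, $Pc$ and $P\hat c$ are bounded in $L^2$, and their
difference tends to zero in $L^1$.

Inequality \eqref{key} applies to both curves, and $e(\hat c)=0$. It gives
\[
\tJ_\zeta(Pc)\le C,\qquad \tJ_\zeta(P\hat c)\le-e_* .
\]
So both functions are bounded in $H^{3/2}$, and their difference tends to
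zero in $H^1$. It follows that $\tJ_\zeta(P\hat c,e^{is})\to0$. By
\eqref{index}, $\liminf\tJ_\zeta(P\hat c)\ge0$. This is a contradiction.

\emph{Step 3.} Every sequence of zeros now has a subsequence converging
to some $(\zeta,P)$ with $0\le P\in\K_\zeta$. By Fatou's lemma
$\int1/P\le1$. Since $P$ is Lipschitz, it has no zero. So the limit lies
in $\M$.
\end{proof}

Thus the Brouwer degree of $Z_\gamma$ at $0$ is defined, and it is
constant along isotopies. Scale $c_*$ to length one. Let $\gamma_*$ be
its arclength parametrization starting at $c_*(0)$, and let $P_*=1/|c_*'|$.

\begin{lemma}\label{degree}
The map $Z_{\gamma_*}$ has degree $\pm1$.
\end{lemma}

\begin{proof}
The components of the lift of $c_*$ lie in $\K_0$, so $(0,P_*)$ is a zero.

At any zero, \eqref{key} forces $A_r\le e_*$ and then $\delta=0$. That
is, $\zeta=0$ and $D=D_*$. Write $c=c_*\circ\psi$, with $\psi(0)=0$. Then
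\begin{equation}\label{psi}
D(s,t)=\frac{D_*(\psi(s)-\psi(t))}{\psi'(s)\psi'(t)} .
\end{equation}
The translates of $D_*$ span $\K_0$. So $D=D_*$ implies that the map
$f\mapsto(f\circ\psi)/\psi'$ preserves $\K_0$. This map sends the
Wronskian $\mathcal W$ of five functions to
$(\psi')^5\,\mathcal W\circ\psi$. Every basis of $\K_0$ has constant
nonzero Wronskian, so $\psi$ is the identity. Hence the zero is unique.

The map $Z_{\gamma_*}$ is differentiable at this zero. We show that its
derivative is injective. Consider a line through the zero, with parameter
$\epsilon$, along which $Z_{\gamma_*}=o(\epsilon)$. By \eqref{key},
\eqref{index}, and Theorem~\ref{path}(3),
\[
0.02|\zeta|^2+\delta\le C|Z_{\gamma_*}|^2=o(\epsilon^2).
\]
So $\zeta=0$ on the line. By Fatou's lemma, $\partial D/\partial\epsilon=0$
at $\epsilon=0$. Let $g=\partial\psi/\partial\epsilon$ there.
Differentiating \eqref{psi} gives
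\[
\big(g(s)-g(t)\big)D_*'(u)=\big(g'(s)+g'(t)\big)D_*(u).
\]
If $g_k\ne0$ for some $k\ne0$, it follows that
$\sin(ku/2)D_*'=k\cos(ku/2)D_*$. Then $D_*$ is a multiple of
$\sin^2(ku/2)$, which contradicts \eqref{Dstar}. So $g\equiv g(0)=0$,
and the direction of the line is zero. The derivative is therefore
invertible, and the local degree is $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
First let $\gamma$ be a smooth trefoil. After scaling and possibly
reflecting it, we can join it to $\gamma_*$ by an isotopy as in
Lemma~\ref{compact}. By Lemmas~\ref{compact} and~\ref{degree}, $Z_\gamma$
has a zero. At that zero, \eqref{key} gives
\[
e(\gamma)\ge A_r+\delta\ge e_* .
\]
If equality holds, then $r=0$ and $\delta=0$, so $D=D_*$. The lifts $X$
of $c$ and $X_*$ of $c_*$ then have the same inner products
$\la X(s),X(t)\ra=-D(s,t)/2$. Since $X_*$ spans $\R^5$, they differ by a
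Lorentz transformation. So $c$ is a M\"obius image of $c_*$. The converse
is the M\"obius invariance of $E$.

Finally, the trefoil is prime. So $E$ attains its minimum among all
rectifiable trefoils \cite[Theorem~4.3]{fhw}, and every minimizer is
smooth \cite{fhw,he}. The general case therefore follows from the smooth
one.
\end{proof}

\section{Other knot types}\label{sec:other}

The knot type was used only to know that $Z_\gamma$ has nonzero degree.
By Lemma~\ref{compact}, the absolute value of this degree is an isotopy
invariant, and $E\ge E(c_*)$ on every knot type where it does not vanish.
It vanishes for the unknot, because \eqref{key} rules out zeros for a
round circle. We have not computed it for any knot other than the unknot
and the trefoils.

\begin{question}
Is the degree of $Z_\gamma$, up to sign, the coefficient of $z^2$ in the
Conway polynomial of $\gamma$?
\end{question}

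\begin{thebibliography}{99}

\bibitem{acfgh}
A.~Abrams, J.~Cantarella, J.~H.~G. Fu, M.~Ghomi, and R.~Howard,
\emph{Circles minimize most knot energies}, Topology \textbf{42} (2003),
381--394.

\bibitem{amn}
I.~Agol, F.~C. Marques, and A.~Neves, \emph{Min-max theory and the energy
of links}, J. Amer. Math. Soc. \textbf{29} (2016), 561--578.

\bibitem{connelly}
R.~Connelly, \emph{Rigidity and energy}, Invent. Math. \textbf{66} (1982),
11--33.

\bibitem{fhw}
M.~H. Freedman, Z.-X. He, and Z.~Wang, \emph{M\"obius energy of knots and
unknots}, Ann. of Math. (2) \textbf{139} (1994), 1--50.

\bibitem{he}
Z.-X. He, \emph{The Euler--Lagrange equation and heat flow for the
M\"obius energy}, Comm. Pure Appl. Math. \textbf{53} (2000), 399--431.

\bibitem{hersch}
J.~Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes
sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{270}
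(1970), A1645--A1648.

\bibitem{kk}
D.~Kim and R.~Kusner, \emph{Torus knots extremizing the M\"obius energy},
Experiment. Math. \textbf{2} (1993), 1--9.

\bibitem{ks}
R.~B. Kusner and J.~M. Sullivan, \emph{M\"obius energies for knots and
links, surfaces and submanifolds}, Geometric Topology (Athens, GA, 1993),
Amer. Math. Soc., 1997, pp.~570--604.

\bibitem{liyau}
P.~Li and S.-T. Yau, \emph{A new conformal invariant and its applications
to the Willmore conjecture and the first eigenvalue of compact surfaces},
Invent. Math. \textbf{69} (1982), 269--291.

\bibitem{luko}
G.~\Luko, \emph{On the mean length of the chords of a closed curve},
Israel J. Math. \textbf{4} (1966), 23--32.

\bibitem{ohara}
J.~O'Hara, \emph{Energy of a knot}, Topology \textbf{30} (1991), 241--247.

\bibitem{survey}
J.~O'Hara, \emph{Energy of knots and the infinitesimal cross ratio},
arXiv:0708.2948.

\end{thebibliography}

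\end{document}
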